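\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Dsc}{{\mathscr D}}
\newcommand{\Ck}{{\mathcal C}}
\newcommand{\Mk}{{\mathcal M}}
\newcommand{\Pk}{{\mathcal P}}
\newcommand{\Rk}{{\mathcal R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gam}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\pb}{\boldsymbol{p}}
\newcommand{\omb}{\boldsymbol{\omega}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Optimal Fourier decay for typical self-conformal measures}
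\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Take any analytic iterated function system on the line or in the complex plane, and perturb its Taylor coefficients by independent amounts, which may be arbitrarily small. We prove that for almost every perturbation the attractor is a Salem set, and every self-conformal measure has Fourier decay with any exponent below one half of its symbolic correlation dimension. No separation or transversality condition is assumed.
\end{abstract}

\maketitle

\section{Introduction}

The Fourier transform of a finite, possibly complex, Borel measure $\mu$ on $\R^d$ will be normalized as
$$
\wh\mu(\xi)=\int_{\R^d} e(\langle \xi,x\rangle)\,d\mu(x),\qquad e(y):=\exp(-2\pi\sqrt{-1}\,y).
$$
For many dynamically defined measures $\wh\mu$ is now known to decay like some power of $|\xi|$. The question studied here is which power.

\begin{defi}
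For $\alpha\ge 0$ let $\Dsc_d(\alpha)$ be the class of probability measures $\mu$ on $\R^d$ with $|\wh\mu(\xi)|=O(|\xi|^{-\alpha})$ as $|\xi|\to\infty$. The {\em Fourier dimension} of a compact set $K\subset\R^d$ is
$$
\dim_F K=\sup\bigl\{s\in[0,d]:\ K\ \mbox{supports a measure in}\ \Dsc_d(s/2)\bigr\}.
$$
One always has $\dim_F K\le\dim_H K$, and $K$ is called a {\em Salem set} if equality holds.
\end{defi}

Let $\K$ be $\R$ or $\C$, identified with $\R^d$ for $d=1$ or $2$. Let $D\subset\C$ be an open convex set containing $0$, whose closure lies in the open unit disc. An {\em analytic iterated function system} (IFS) consists of $m\ge2$ maps $f_1,\ldots,f_m$, holomorphic and injective near $\overline D$, such that $f_i(\overline D)\subset D$ and $|f_i'|<1$ on $\overline D$. When $\K=\R$ we also require that $f_i$ be real on $D\cap\R$. After an affine change of variable, this covers every real-analytic IFS on a compact interval with $0<|f_i'|<1$. Affine maps and arbitrary overlaps are allowed.

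Let $\Sigma=\{1,\ldots,m\}^\N$. For a finite word $u=u_1\ldots u_n$, let $[u]\subset\Sigma$ be its cylinder, $f_u=f_{u_1}\circ\cdots\circ f_{u_n}$, and $r_u=\sup_D|f_u'|$. The coding map is $\Pi(\om)=\lim_n f_{\om|n}(0)$, and $K=\Pi(\Sigma)\subset\K$ is the attractor. For a probability vector $\pb>0$, the image $\Pi(\pb^\N)$ is called a {\em self-conformal measure}. We give $\Sigma$ the metric $\varrho(\om,\om')=r_{\om\wedge\om'}$, where $\om\wedge\om'$ is the longest common prefix. The {\em symbolic correlation dimension} of a probability measure $P$ on $\Sigma$ is
$$
\tau(P)=\sup\Bigl\{s\ge0:\ \iint\varrho(\om,\om')^{-s}\,dP(\om)\,dP(\om')<\infty\Bigr\}.
$$
In particular, $\tau(\pb):=\tau(\pb^\N)$ is the critical exponent of the series $\sum_u p_u^2r_u^{-s}$, where $p_u=p_{u_1}\cdots p_{u_n}$. For similitudes it solves $\sum_i p_i^2r_i^{-\tau}=1$. The map $\Pi$ is Lipschitz, and a measure in $\Dsc_d(\alpha)$ has finite $s$-energy for $s<\min\{2\alpha,d\}$, see \cite{Mat}. Therefore
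\begin{equation}\label{upper}
\Pi P\in\Dsc_d(\alpha)\ \implies\ \min\{2\alpha,d\}\le\tau(P).
\end{equation}
We will show that for typical systems there is no other obstruction.

\subsection{Background}
For Bernoulli convolutions, Erd\H{o}s \cite{Erd1,Erd2} found parameters for which the Fourier transform does not tend to zero, and then proved power decay for almost all parameters. Kahane \cite{Kah1} observed that the exceptional set has dimension zero. Solomyak extended the Erd\H{o}s--Kahane method to non-homogeneous self-similar measures on the line \cite{Sol1}, to homogeneous self-affine measures with diagonal linear part \cite{Sol2}, and to homogeneous self-similar measures in higher dimensions \cite{Sol3}. The homogeneous self-affine measures with no decay were recently characterized by Feng and Yi \cite{FY}. The exponents produced by the Erd\H{o}s--Kahane method are small, and far from the bound \eqref{upper}.

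The study of non-linear systems began with the work of Kaufman \cite{Kau1} and Queff\'elec and Ramar\'e \cite{QR} on continued fractions. It was continued by Jordan and Sahlsten \cite{JS}, Bourgain and Dyatlov \cite{BD}, Sahlsten and Stevens \cite{SS}, and many others. By the results of Algom, Rodriguez Hertz, and Wang \cite{ARW1}, Baker and Sahlsten \cite{BS}, Baker and Banaji \cite{BB}, and Algom, Chang, Wu, and Wu \cite{ACWW}, every non-atomic self-conformal measure of a real-analytic IFS containing a non-affine map has power decay. See \cite{ARW2} for the plane. Here too the exponents are either unspecified or well below one half of the dimension.

Salem sets are usually obtained in other ways. The constructions of Salem \cite{Sal} and Bluhm \cite{Blu} introduce new random parameters at every scale, which destroys the invariance under a fixed IFS. Kahane \cite{Kah2} proved that the Brownian image of any given compact set is almost surely Salem, and Ekstr\"om \cite{Eks} obtained related results for random diffeomorphisms, with bounds that deteriorate as the smoothness increases. Kaufman's deterministic example \cite{Kau2} comes from well approximable numbers. As far as we know, no attractor of a finite analytic IFS of non-integer dimension had been shown to be Salem.

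The Hausdorff dimension is much better understood. It has the expected value for non-degenerate analytic systems with exponential separation, by Rapaport \cite{Rap} and Feng and Rapaport \cite{FR}; see \cite{BKT,Kae} for the genericity of this condition. Typical absolute continuity of self-conformal measures has been established in families satisfying a transversality condition, see \cite{PS,BSSS,CS}.

\subsection{Statement of results}
Fix an arbitrary analytic IFS $\{f_i\}_{i=1}^m$. For $t=(t_{i,k})_{1\le i\le m,\,k\ge0}$ let
$$
f_i^t(x)=f_i(x)+\sum_{k=0}^\infty t_{i,k}x^k,\qquad \|t\|=\sum_{i,k}|t_{i,k}|.
$$
There are $\eps_0>0$, numbers $0<r_-<r_+<1$, and a compact convex set $D'\subset D$ containing $0$, such that for every $t$ in the complex ball $\Omega=\{\|t\|<\eps_0\}$ the maps $f_i^t$ are injective on $D$, send $D$ into $D'$, and satisfy $r_-\le|(f_i^t)'|\le r_+$. Choose {\em any} positive numbers $\delta_k$ with $m\sum_k\delta_k<\eps_0/2$. Our parameter space is
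$$
Q=\{t:\ t_{i,k}\in\K,\ |t_{i,k}|\le\delta_k\ \mbox{for all}\ i,k\},
$$
with the product $dt$ of the normalized Lebesgue measures on the factors. The $\delta_k$ may decrease as fast as we please, so the perturbations may be taken to be entire functions. We write $\Pi_t$, $K_t$, $\varrho_t$, $\tau_t$ for the objects associated with $\{f_i^t\}$, put $\mu(t,\pb)=\Pi_t(\pb^\N)$, and denote by $\dim_t$ the Hausdorff dimension in the metric $\varrho_t$. Thus $\dim_t\Sigma$ is the root of Bowen's pressure equation.

\begin{theorem}\label{th-main}
For almost every $t\in Q$:

{\bf (i)} the attractor $K_t$ is a Salem set of dimension $\min\{d,\dim_t\Sigma\}$;

{\bf (ii)} $\mu(t,\pb)\in\Dsc_d(\alpha)$ for all $\pb>0$ and all $\alpha<\tau_t(\pb)/2$.

\noindent
Moreover, given a non-empty compact set $E\subset\Sigma$ and a probability measure $P$ on $\Sigma$, for almost every $t$ the set $\Pi_t(E)$ is a Salem set of dimension $\min\{d,\dim_tE\}$, and $\Pi_tP\in\Dsc_d(\alpha)$ for all $0\le\alpha<\tau_t(P)/2$.
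\end{theorem}

By \eqref{upper}, the exponent $\tau_t/2$ is best possible whenever $\tau_t<d$. The last assertion says that the coding map of a typical analytic IFS has the property which Kahane established for Brownian motion.

We deduce the theorem from a moment estimate. Let $\Mk$ be the set of complex measures on $\Sigma$ of total variation one. For $P\in\Mk$ put
$$
\Ck_t(P,r)=(|P|\times|P|)\{(\om,\om'):\ \varrho_t(\om,\om')\le r\}.
$$

\begin{theorem}\label{th-moment}
Almost every $t^0\in Q$ has the following property. For any $q\in\N$ and $\eps\in(0,1)$ there are a neighborhood $U$ of $t^0$ in $Q$ and a constant $C$ such that, for all $P\in\Mk$ and $R\ge1$,
$$
\int_U R^{-d}\int_{R/2\le|\xi|\le2R}\bigl|\wh{\Pi_tP}(\xi)\bigr|^{2q}\,d\xi\,dt\ \le\ CR^{\eps}\,\Ck_{t^0}(P,R^{\eps-1})^q.
$$
\end{theorem}

\begin{proof}[Reduction of Theorem~\ref{th-main} to Theorem~\ref{th-moment}]
By the chain rule, $\log r_u$ is a Lipschitz function of $t\in Q$, with constant $O(|u|)$. Hence for each $\eps>0$,
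\begin{equation}\label{metrics}
\varrho_{t^0}^{1+\eps}\le\varrho_t\le\varrho_{t^0}^{1-\eps}\quad\mbox{whenever $\|t-t^0\|$ is small enough.}
\end{equation}
Also, $\Ck_t(P,r_+^n)\ge\sum_{|u|=n}|P|([u])^2\ge m^{-n}$, so $\Ck_t(P,r)\ge r^B/m$ for $r\le1$, with a fixed $B$.

Let $R$ run over the powers of $2$, and let $\Pk_R\subset\Mk$ be given finite sets of cardinality $R^{O(1)}$. We claim that for almost every $t$, every rational $\eps\in(0,\frac12)$, and all sufficiently large $R$,
\begin{equation}\label{union}
\bigl|\wh{\Pi_tP}(\xi)\bigr|\le R^\eps\,\Ck_t(P,R^{2\eps-1})^{1/2}\quad\mbox{for all}\ P\in\Pk_R,\ \ \tfrac23R\le|\xi|\le\tfrac32R.
\end{equation}
Take $t^0$ and $U$ from Theorem~\ref{th-moment}, with $U$ so small that \eqref{metrics} holds on it. If \eqref{union} fails for some $t\in U$, $P$ and $\xi$, then $|\wh{\Pi_tP}(\xi)|>a:=R^\eps\Ck_{t^0}(P,R^{\eps-1})^{1/2}$. The function $\wh{\Pi_tP}$ is $2\pi$-Lipschitz, so its modulus exceeds $a/2$ on a ball of radius $cR^{-B}$. By Theorem~\ref{th-moment}, the set of such $t\in U$ has measure at most $C\,\#\Pk_R\cdot R^{d+Bd+\eps-2q\eps}$. This is summable in $R$ if $q$ was chosen large enough. By the Borel--Cantelli lemma the claim holds almost everywhere in $U$. Countably many of the sets $U$ cover almost all of $Q$, and the claim follows.

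If $s<\tau_t(P)$, then $\Ck_t(P,r)=O(r^s)$ by Markov's inequality. So \eqref{union} with $\Pk_R=\{P\}$ proves the assertion about $P$.

For (ii), fix $A\in\N$ and let $\Pk_R$ consist of the Bernoulli measures whose weights $\pb'$ lie in an $R^{-A}$-net of the simplex. Given $\pb>0$, take the nearest point $\pb'$ of the net. Coupling the digits one by one shows that the Fourier transforms of $\mu(t,\pb)$ and $\mu(t,\pb')$ at $\xi$ differ by $O(|\xi|R^{-A})$. The two values of $\Ck_t(\cdot,R^{2\eps-1})$ are comparable, since only words of length $O(\log R)$ are involved. As $A$ is arbitrary, (ii) follows.

Finally, for each $t^0$ in a countable dense subset of $Q$ and each rational $0<s<\dim_{t^0}E$, Frostman's lemma gives a probability measure $P$ on $E$ with $\tau_{t^0}(P)\ge s$. Applying the assertion already proved to these countably many measures, and using \eqref{metrics}, we get $\dim_F\Pi_t(E)\ge\min\{d,\dim_tE\}$ for almost every $t$. On the other hand, $\dim_H\Pi_t(E)\le\min\{d,\dim_tE\}$, since $\Pi_t$ is Lipschitz. The case $E=\Sigma$ is (i).
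\end{proof}

The proof of Theorem~\ref{th-moment} iterates an $L^{2q}$ orthogonality estimate over the scales. This scheme is familiar from harmonic analysis: see C\'ordoba \cite{Cor} for the biorthogonality argument, and {\L}aba and Wang \cite{LW} for an iteration on Cantor sets. The main point is to obtain the estimate for one scale when the same parameters govern all scales. For this we study the stationary points of the relevant phase functions, using the limit geometries of Sullivan \cite{Sul} (see also \cite{MY}). Parameter spaces like $Q$, and the use of interpolation to perturb finite orbits, are taken from the theory of prevalence, see \cite{KH}.

Since $\tau_t$ may exceed $d$, the theorem also applies to densities.

\begin{corollary}
For almost every $t\in Q$ and all $\pb>0$, the measure $\mu(t,\pb)$ has a density in $L^2(\R^d)$ if $\tau_t(\pb)>d$, and a density in $C^k(\R^d)$ if $\tau_t(\pb)>2(d+k)$. It has no $L^2$ density if $\tau_t(\pb)<d$.
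\end{corollary}

\begin{proof}[Proof (derivation)]
The first two statements follow from Theorem~\ref{th-main}(ii), by Plancherel's theorem and Fourier inversion. A measure with an $L^2$ density has finite $s$-energy for all $s<d$, which forces $\tau_t(\pb)\ge d$.
\end{proof}

There is also a non-linear counterpart of the theorem of \cite{Sol2} on diagonal systems. Take $n$ analytic IFS on $\R$, each with $m$ maps, and let $Q_1,\ldots,Q_n$ be their parameter spaces. Acting coordinatewise, they define an IFS on $\R^n$ for each $t=(t^{(1)},\ldots,t^{(n)})\in Q_1\times\cdots\times Q_n$. Let $\Pi^{(l)}_t$ and $\tau^{(l)}_t$ refer to the $l$-th coordinate.

\begin{corollary}\label{cor-diag}
For almost every $t$ and all $\pb>0$, the invariant measure of this IFS with weights $\pb$ belongs to $\Dsc_n(\alpha)$ for all $\alpha<\frac12\min_l\tau_t^{(l)}(\pb)$.
\end{corollary}

\begin{proof}[Proof (derivation)]
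Consider the frequencies $\xi$ whose largest coordinate in modulus is $\xi_l$, and fix $t^{(k)}$ for $k\ne l$. The Fourier transform at $\xi$ equals $\wh{\Pi^{(l)}_tP}(\xi_l)$, where $dP=e(\sum_{k\ne l}\xi_k\Pi_t^{(k)})\,d\pb^\N$. Here $|P|=\pb^\N$, and $P$ does not depend on $t^{(l)}$. Apply \eqref{union} to the measures $P$ coming from an $R^{-A}$-net in the variables $\pb$ and $\xi_k\in[-2R,2R]$, $k\ne l$. Then conclude as in the proof of (ii), and use Fubini's theorem.
\end{proof}

\begin{remark}
{\bf (a)} Start from a homogeneous self-affine IFS with linear part ${\rm Diag}[\theta_1^{-1},\ldots,\theta_n^{-1}]$, $|\theta_l|>1$, as in \cite{Sol2}. By \eqref{metrics}, as $\sum_k\delta_k\to0$ the exponent in Corollary~\ref{cor-diag} tends to
$$
\frac{-\log\sum_ip_i^2}{2\log\max_l|\theta_l|}\,.
$$
When $\min_l\tau^{(l)}_t(\pb)<1$, the exponent in the corollary is optimal, by \eqref{upper} applied to a coordinate projection.

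{\bf (b)} We do not prove that $\tau_t(\pb)/2$ is optimal when $\tau_t(\pb)\ge d$. As in the Erd\H{o}s--Kahane method, the exceptional set is not explicit, so we obtain no specific Salem attractor.

{\bf (c)} For fixed $q$ and $\eps$ the proof averages over finitely many coefficients only, but their number is not bounded as $q\to\infty$ and $\eps\to0$. The theorem therefore says nothing about finite-dimensional families, such as Schottky limit sets or quadratic Julia sets.
\end{remark}

\subsection{Affine systems}
Some restriction on the family is necessary, since the theorem is false within the class of homogeneous affine systems. Let $K$ be the attractor of $\{\lambda x+a_i\}_{i=1}^m$ on $\R$, with disjoint pieces and $0<\lambda<\frac{2}{m(m+1)}$. Then $K+K$ is generated by $m(m+1)/2$ maps of ratio $\lambda$. If $\mu\in\Dsc_1(\alpha)$ is supported on $K$, then $\mu*\mu\in\Dsc_1(2\alpha)$ is supported on $K+K$. Hence
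$$
\dim_FK\le\frac{\log(m(m+1)/2)}{2\log(1/\lambda)}<\frac{\log m}{\log(1/\lambda)}=\dim_HK.
$$
The cause of this well-known obstruction is that two points can exchange their $k$-th digits, independently for each $k$, without changing their sum. Proposition~\ref{prop-count} below shows that the exchanges which persist to first order under non-linear perturbations contribute only a polynomial factor, instead of an exponential one.

\section{Proofs}

We begin with two general lemmas. The first is a case of Finner's inequality \cite{Fin}.

\begin{lemma}\label{lem-CS}
Consider finitely many variables, each ranging over a finite set. Let $H_1,\ldots,H_N\ge0$ be functions, each of some subset of the variables. If every variable occurs in at least two of the functions, then
$$
\sum\prod_{j=1}^NH_j\le\prod_{j=1}^N\|H_j\|_2.
$$
Here the sum is over all the variables, and $\|H_j\|_2$ is the $\ell^2$ norm in the variables of $H_j$.
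\end{lemma}

\begin{proof}
Sum first over one variable, which occurs in $k\ge2$ functions. By H\"older's inequality and $\|\cdot\|_{\ell^k}\le\|\cdot\|_{\ell^2}$, we get an upper bound by replacing each of these functions with its $\ell^2$ norm in that variable. Continue by induction.
\end{proof}

The second is a quasi-analyticity statement, of a kind going back to Beurling \cite{Beu} and Gonchar.

\begin{lemma}\label{lem-unique}
Let $\Lambda_k$ be rational functions of bounded degree, and let $\vartheta\in(0,1)$. Suppose that $\Lambda_k(\zeta)=O_\zeta(\vartheta^k)$ for almost every $\zeta\in\C$. If $S=\sum_k\Lambda_k$ vanishes on a set of positive area, then $S=0$ almost everywhere.
\end{lemma}

\begin{proof}
Suppose not. For large $n$ the partial sum $S_n=\sum_{k\le n}\Lambda_k$ is then a non-zero rational function with $O(n)$ zeros and poles $a$. The gradient of $u_n=\frac1n\log|S_n|$ is at most $\frac1n\sum_a|\zeta-a|^{-1}$ in modulus, so it is bounded in $L^{3/2}$ of any disc. Hence the truncations $\max\{\log\vartheta,\min\{u_n,0\}\}$ are bounded in $W^{1,3/2}_{\rm loc}$. Almost everywhere on $\{S\ne0\}$ we have $u_n\to0$. Almost everywhere on $\{S=0\}$ we have $S_n=O_\zeta(\vartheta^n)$. So the truncations converge almost everywhere to $(\log\vartheta){\bf 1}_{\{S=0\}}$, and this function belongs to $W^{1,3/2}_{\rm loc}$. A Sobolev function on $\C$ taking at most two values is constant almost everywhere, which is a contradiction.
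\end{proof}

Next we specify the parameters $t^0$ for which Theorem~\ref{th-moment} will be proved. Let $\Gamma_t$ be the directed graph with vertex set $D\cap\K$ which has, for each vertex $y$ and each $i\le m$, an edge $(y,i)$ with label $i$, leading from $y$ to $f_i^t(y)$. Cycles are understood to have no repeated vertices, and may have length one or two. The {\em multiplier} of a directed cycle is the product of $(f_i^t)'(y)$ over its edges $(y,i)$. We call $t\in Q$ {\em generic} if
\begin{enumerate}
\item[(G1)] no finite subgraph of $\Gamma_t$ has more edges than vertices;
\item[(G2)] the multiplier of every directed cycle of $\Gamma_t$ is transcendental.
\end{enumerate}
By (G1), each connected component contains at most one cycle, even if directions are ignored. In particular, a closed directed walk just winds several times around a directed cycle.

\begin{lemma}\label{lem-generic}
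Almost every $t\in Q$ is generic.
\end{lemma}

\begin{proof}
Fix a finite labelled directed graph with $V$ vertices and $V'>V$ edges, in which edges leaving the same vertex have different labels. Fix all $t_{i,k}$ with $k\ge2V$, and let $t'$ denote the remaining coordinates. A copy of the graph in $\Gamma_t$ is a tuple of distinct points $y=(y_1,\ldots,y_V)$ satisfying $V'$ equations of the form $f_i^t(y_a)=y_b$. By Lagrange interpolation, the differentials of these equations with respect to $t'$ are independent. So the solutions $(y,t')$ form a manifold of dimension $\dim t'+V-V'<\dim t'$ over $\K$, and its projection to the $t'$-space is a null set.

For a directed cycle with $V$ vertices and a prescribed multiplier there are $V+1$ equations. They are again independent: by Hermite interpolation, the values and the (non-zero) derivatives of $f_i^t$ at distinct points can be varied independently. It remains to apply Fubini's theorem and to take the union over all graphs and all algebraic numbers.
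\end{proof}

Finally, we recall the limit geometries. For a finite word $v$ and $t\in\Omega$ let
$$
g_v^t(x)=\frac{f_v^t(x)-f_v^t(0)}{(f_v^t)'(0)},\qquad x\in D.
$$
By bounded distortion, $|(f_v^t)'|\asymp r_v$ on $D$, uniformly in $v$ and $t$, so these functions are uniformly bounded. Taylor's formula for $f_i^t$ gives
\begin{equation}\label{shape}
g_{iv}^t-g_v^t=O(r_v)\quad\mbox{uniformly on}\ D.
\end{equation}
Hence for every left-infinite word $v=\ldots v_2v_1v_0$ the limit $g_v^t=\lim_ng^t_{v_{n-1}\ldots v_0}$ exists, uniformly in $v$, $t$ and $x$. It is injective on $D$, by Hurwitz's theorem.

\subsection{Proof of Theorem~\ref{th-moment}}
Fix a generic $t^0$ and $q\in\N$. From now on $f_i,\Pi,r_u,g_v,\Gamma$, written without $t$, refer to $t^0$. We use the pairing $\langle\xi,x\rangle={\rm Re}(\xi x)$; for $\K=\C$ this only replaces $\xi$ by $\bar\xi$.

Let $s_j=1$ for $1\le j\le q$ and $s_j=-1$ for $q<j\le2q$. For a tuple $\omb=(\om^1,\ldots,\om^{2q})\in\Sigma^{2q}$ and a finite or left-infinite word $v$, define the phase function
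$$
\Phi_{v,\omb}(t)=\sum_{j=1}^{2q}s_j\,g_v^t\bigl(\Pi_t(\om^j)\bigr).
$$
These functions are holomorphic and uniformly bounded on $\Omega$. For left-infinite $v$ they depend continuously on $(v,\omb)$ in the supremum norm. We call $\omb$ {\em stationary} if there is a left-infinite $v$ such that
\begin{equation}\label{stat}
\Phi_{v,\omb}(t^0)=0\quad\mbox{and}\quad\frac{\partial\Phi_{v,\omb}}{\partial t_{i,k}}(t^0)=0\ \ \mbox{for all}\ i,k.
\end{equation}

For $0<\rho<\frac13$ let $W$ be the set of words $u$ such that $r_u\le\rho$, while $r_{u'}>\rho$ for every proper prefix $u'$ of $u$. The corresponding cylinders partition $\Sigma$, and $r_u\asymp\rho$ for $u\in W$. Let $\Rk\subset W^{2q}$ be the set of tuples $(u_1,\ldots,u_{2q})$ for which $[u_1]\times\cdots\times[u_{2q}]$ contains a stationary tuple. The theorem rests on two propositions.

\begin{prop}\label{prop-count}
There is $C$, independent of $\rho$, such that for all non-negative numbers $(a_u)_{u\in W}$,
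$$
\sum_{(u_1,\ldots,u_{2q})\in\Rk}a_{u_1}\cdots a_{u_{2q}}\le C\Bigl(\log\frac1\rho\Bigr)^C\Bigl(\sum_{u\in W}a_u^2\Bigr)^q.
$$
\end{prop}

To state the second, take $N\in\N$ and a small $\delta>0$. Split $t=(t',t'')$, where $t'$ consists of the $t_{i,k}$ with $k<N$. Let $\chi\ge0$ be a smooth function of $t'\in\K^{mN}$, equal to $1$ on the $\delta$-ball around $(t^0)'$ and supported in the $2\delta$-ball. Let $\psi:\K\to[0,1]$ be a smooth radial function, equal to $1$ for $\frac12\le|\eta|\le2$ and supported in $\frac14\le|\eta|\le4$. Given $t''$ with entries in $\K$ and $\|t''-(t^0)''\|<\delta$, put
$$
\|G\|_S=\Bigl(S^{-d}\iint|G(\eta,t)|^{2q}\,\psi(\eta/S)\chi(t')\,d\eta\,dt'\Bigr)^{1/2q}.
$$
Given $P\in\Mk$ and a finite word $v$, let $P_v(X)=P(vX)$ for $X\subset\Sigma$, and define
$$
G_v(\eta,t)=\int_\Sigma e\bigl(\langle\eta,g_v^t(\Pi_t(\om))\rangle\bigr)\,dP_v(\om),\qquad E_n(S)=\sum_{v\in W^n}\|G_v\|_S^2.
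$$
In the last sum, $v$ runs over the concatenations of $n$ words from $W$. Note that $G_\emptyset(\eta,t)=\wh{\Pi_tP}(\eta)$.

\begin{prop}\label{prop-step}
There is $C_1\ge1$ such that for every $\rho$ one can choose $N$, $\delta$ and $n_0$ with the following property. For all $A>0$, $n\ge0$ and $S\ge1$,
$$
E_n(S)\le M_n\max_{\rho S/C_1\le S'\le C_1\rho S}E_{n+1}(S')+C_{A,\rho}\,S^{-A},
$$
uniformly in $P$ and $t''$. Here $M_n=C_1(\log\frac1\rho)^{C_1}$ for $n\ge n_0$, and $M_n=C_1\#W$ for $n<n_0$.
\end{prop}

Let us deduce the theorem. Given $\eps$, fix $\rho$ so small that
$$
\rho\le(\rho/C_1)^{1-\eps/2}\quad\mbox{and}\quad C_1\bigl(\log\tfrac1\rho\bigr)^{C_1}\le\rho^{-\eps/q}.
$$
We may assume that $R$ is large. Let $n$ be maximal with $R(\rho/C_1)^n\ge R^{\eps/2}$. Then $R^{-1}\le\rho^n=O(R^{-(1-\eps/2)^2})$. So $\rho^n\le R^{\eps-1}$ and $M_0\cdots M_{n-1}=O(R^{\eps/q})$. For $v\in W^n$ we have $r_v\le\rho^n$ and $|G_v|\le|P|([v])$, hence $E_n(S)=O(\Ck_{t^0}(P,R^{\eps-1}))$ for every $S$. Apply Proposition~\ref{prop-step} $n$ times, starting from $S=R$. All the scales that occur are at least $R^{\eps/2}$, so
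$$
E_0(R)\le CR^{\eps/q}\bigl(\Ck_{t^0}(P,R^{\eps-1})+nR^{-A\eps/2}\bigr).
$$
Since $\Ck_{t^0}(P,r)\ge r^B/m$, the second term is absorbed by the first when $A$ is large. Raising to the power $q$ and integrating over $t''$ gives Theorem~\ref{th-moment}, with $U=\{t\in Q:\|t-t^0\|<\delta\}$.

\begin{proof}[Proof of Proposition~\ref{prop-step}]
Let $Y$ be the union of the sets $[u_1]\times\cdots\times[u_{2q}]$ over the tuples in $W^{2q}\setminus\Rk$. It is compact and contains no stationary tuple. The space of left-infinite words is also compact. Hence there are $N$ and $c>0$ such that $|\Phi_{v,\omb}|+|\nabla_{t'}\Phi_{v,\omb}|\ge2c$ at $t^0$, for all left-infinite $v$ and all $\omb\in Y$. By \eqref{shape} and Cauchy's estimates, we can choose $n_0$ and $\delta$ so that
\begin{equation}\label{nonstat}
|\Phi_{v,\omb}(t)|+|\nabla_{t'}\Phi_{v,\omb}(t)|\ge c\quad\mbox{for}\ \ \omb\in Y,\ |v|\ge n_0,\ \|t-t^0\|\le3\delta.
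\end{equation}
Decreasing $\delta$, we may also assume that $|(f_u^t)'(0)|$ is within a factor $2$ of $|f_u'(0)|$ for these $t$ and all $u\in W$.

Write $G_v=\sum_{u\in W}G_{v,u}$, where $G_{v,u}$ is the part of the integral over $[u]$. We have
$$
|G_v(\eta,t)|^{2q}=\int_{\Sigma^{2q}}e\bigl(\langle\eta,\Phi_{v,\omb}(t)\rangle\bigr)\,d\bigl(P_v^{\,q}\times\overline{P_v}^{\,q}\bigr)(\omb).
$$
Let $|v|\ge n_0$. A tuple $\omb\in Y$ contributes to $\|G_v\|_S^{2q}$ the integral
$$
\iint e\bigl(S\langle\eta,\Phi_{v,\omb}(t)\rangle\bigr)\psi(\eta)\chi(t')\,d\eta\,dt'.
$$
By \eqref{nonstat}, the gradient of $\langle\eta,\Phi_{v,\omb}(t)\rangle$ with respect to $(\eta,t')$ is bounded away from zero on the support of the integrand. Its derivatives of each order are uniformly bounded. Repeated integration by parts \cite[Theorem 7.7.1]{Hor} shows that the integral is $O_{A,\rho}(S^{-Aq})$. By H\"older's inequality, a tuple in $\Rk$ contributes at most $\prod_j\|G_{v,u_j}\|_S$. Using Proposition~\ref{prop-count} and taking $q$-th roots, we obtain
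\begin{equation}\label{decouple}
\|G_v\|_S^2\le C\Bigl(\log\frac1\rho\Bigr)^C\sum_{u\in W}\|G_{v,u}\|_S^2+C_{A,\rho}\,S^{-A}|P|([v])^2.
\end{equation}
For $n<n_0$ we use instead the trivial bound $\|G_v\|_S^2\le\#W\sum_u\|G_{v,u}\|_S^2$.

It remains to rescale. Let $\kappa=\kappa(t)=(f_{vu}^t)'(0)/(f_v^t)'(0)\in\K$. Then $|\kappa|\asymp\rho$, with constants independent of $\rho$. Since $g_v^t\circ f_u^t=g_v^t(f_u^t(0))+\kappa g_{vu}^t$, we have $|G_{v,u}(\eta,t)|=|G_{vu}(\kappa\eta,t)|$. Changing the variable $\eta$ for each fixed $t$ gives
$$
\|G_{v,u}\|_S^2\le C\sum_{S'}\|G_{vu}\|_{S'}^2,
$$
where $S'$ runs over the boundedly many powers of $2$ in $[\rho S/C,C\rho S]$. Substitute this into \eqref{decouple} and sum over $v\in W^n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-count}]
Let $\omb$ be stationary, let $v$ be as in \eqref{stat}, and put $g=g_v$. With $\sigma$ denoting the shift, write
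$$
y_{j,k}=\Pi(\sigma^k\om^j),\qquad x_j=y_{j,0}.
$$
For $k\ge1$, the edge $e_{j,k}=(y_{j,k},\om^j_k)$ of $\Gamma$ leads from $y_{j,k}$ to $y_{j,k-1}$. Thus $\om^j$ determines an infinite directed walk ending at $x_j$. To the step $e_{j,k}$ we assign the weight
$$
c_{j,k}=s_j\,g'(x_j)\,f'_{\om^j|k-1}(y_{j,k-1}),\qquad\mbox{so that}\quad|c_{j,k}|\asymp r_{\om^j|k}.
$$

\begin{lemma}\label{lem-flow}
For every edge $e$ of $\Gamma$ we have $\sum_{(j,k):\,e_{j,k}=e}c_{j,k}=0$.
\end{lemma}

We postpone the proof of the lemma and finish that of the proposition. Let $u_j\in W$ be the prefix of $\om^j$, and let $\beta_j$ be the finite walk formed by the edges $e_{j,k}$ with $k\le|u_j|$. Its length is at most $L:=\max_{u\in W}|u|=O(\log\frac1\rho)$.

{\em All but $O(1)$ of the edges of $\beta_1\cup\cdots\cup\beta_{2q}$ lie on at least two of these walks.} To see this, let $e$ be an edge of the $j$-th infinite walk, and let $k$ be the smallest index with $e_{j,k}=e$. If this walk uses $e$ exactly $n\in[2,\infty]$ times, then between these visits it winds around a directed cycle, with multiplier $\lambda$ say. The total weight that it places on $e$ is then $c_{j,k}(1-\lambda^n)/(1-\lambda)$. Since $|\lambda|\le r_+$, the total weight is in every case comparable to $|c_{j,k}|$ in modulus. If $e$ lies on $\beta_j$, it is therefore at least $c\rho$. By Lemma~\ref{lem-flow}, some walk with index $j'\ne j$ places on $e$ a total weight of modulus at least $c\rho/2q$. Hence $e=e_{j',k'}$ for some $k'\le|u_{j'}|+O(1)$. There are only $O(1)$ such pairs $(j',k')$ with $k'>|u_{j'}|$, which proves the claim.

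Now consider the finite graph $\Delta=\beta_1\cup\cdots\cup\beta_{2q}$. Mark the endpoints of the walks, of which there are at most $4q$, and all vertices of degree at least three (a loop counts twice). Every vertex of degree one is an endpoint, and $\sum_{y\in\Delta}(\deg y-2)\le0$ by (G1). So at most $8q$ vertices are marked. Every unmarked vertex has one incoming and one outgoing edge. The marked vertices thus cut $\Delta$ into directed {\em arcs}, and by (G1) there are at most $8q$ arcs. Each $\beta_j$ is a concatenation of whole arcs.

Define the {\em type} of $\omb$ to consist of the abstract graph of marked vertices and arcs, the lengths of the arcs, the $2q$ walks in this abstract graph, and the edge labels on those arcs which lie on only one walk. There are $O(1)$ choices for the graph and at most $L^{8q}$ for the lengths. Each component has at most one cycle, so a directed walk is determined by its endpoints and the number of its passages through a fixed edge of that cycle. This leaves $O(L)$ choices for each walk. By the claim there are $O(1)$ choices for the labels. Altogether there are $O(L^{10q})$ types.

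Choose one stationary $\omb$ for each element of $\Rk$, and fix a type. Regard the label sequences of the arcs lying on two or more walks as variables. The word $u_j$ is read off from $\beta_j$, so it is an injective function of the variables attached to the arcs of $\beta_j$. Put $a_u=0$ for $u\notin W$. Then $H_j=a_{u_j}$ is a function of those variables, with $\|H_j\|_2^2\le\sum_ua_u^2$. By Lemma~\ref{lem-CS}, the elements of $\Rk$ of the given type contribute at most $(\sum_ua_u^2)^q$. Summing over the types proves the proposition.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-flow}]
The derivative of $\Phi_{v,\omb}$ has one part coming from the points $x_j$ and another coming from the limit geometry $g$. We compute both, and then show that the second must vanish by itself. For $k\ge0$ put
$$
F_k=f_{v_{k-1}}\circ\cdots\circ f_{v_0},\qquad z_k=F_k(0),\qquad\gam_k=F_k'(0),\qquad g_k=\frac{F_k-z_k}{\gam_k},
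$$
and let $\Phi_k=\sum_js_jg_k(x_j)$. By \eqref{shape} and the first equation in \eqref{stat}, $\Phi_k=O(|\gam_k|)$. Thus
$$
\sum_js_j=0\qquad\mbox{and}\qquad\sum_js_j\bigl(F_k(x_j)-z_k\bigr)=\gam_k\Phi_k=O(|\gam_k|^2).
$$
Let $Z_k\subset D'$ be the convex hull of $z_k$ and the points $F_k(x_j)$. It has diameter $O(|\gam_k|)$. By Taylor's formula, every function $H$ holomorphic near $Z_k$ satisfies
\begin{equation}\label{taylor}
\Bigl|\gam_{k+1}^{-1}\sum_js_jH(F_k(x_j))\Bigr|\le C|\gam_k|\max_{Z_k}\bigl(|H'|+|H''|\bigr).
\end{equation}

\smallskip
{\em Step 1: the derivative.} Fix a letter $i$ and $\zeta\in\C$ with $|\zeta|>1$. The function $h(x)=1/(\zeta-x)$ has summable Taylor coefficients. Let a dot denote the derivative at $t^0$ in the (complex) direction which adds $h$ to $f_i$ and leaves the other maps unchanged. By \eqref{stat}, $\dot\Phi_{v,\omb}=0$. Since $\Phi_n=\gam_n^{-1}\sum_js_jF_n(x_j)$, the chain rule gives
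\begin{equation}\label{chain}
\dot\Phi_n=\sum_js_jg_n'(x_j)\dot x_j+\sum_{k<n:\ v_k=i}\gam_{k+1}^{-1}\sum_js_j(\varphi_{k,n}h)(F_k(x_j))-\Phi_n\frac{\dot\gam_n}{\gam_n},
\end{equation}
where
$$
\dot x_j=\sum_{k\ge1:\ \om^j_k=i}f'_{\om^j|k-1}(y_{j,k-1})\,h(y_{j,k}),\qquad
\varphi_{k,n}(y)=\frac{f'_{v_{n-1}\ldots v_{k+1}}(f_{v_k}(y))}{f'_{v_{n-1}\ldots v_{k+1}}(z_{k+1})}.
$$
The functions $\varphi_{k,n}$ are holomorphic and uniformly bounded on $D$. By \eqref{shape}, as $n\to\infty$ they converge to functions $\varphi_k$ with $\varphi_k(z_k)=1$. By \eqref{taylor}, the $k$-th term of the middle sum in \eqref{chain} is $O(|\gam_k|)$, uniformly in $n$. The last term of \eqref{chain} tends to zero, because $\dot\gam_n/\gam_n=O(n)$. Letting $n\to\infty$, we obtain
\begin{equation}\label{identity}
\sum_{k\ge0:\ v_k=i}\Lambda_k(\zeta)+\sum_{(j,k):\ \om^j_k=i}\frac{c_{j,k}}{\zeta-y_{j,k}}=0,
\end{equation}
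where
$$
\Lambda_k(\zeta)=\frac1{\gam_{k+1}}\sum_j\frac{s_j\,\varphi_k(F_k(x_j))}{\zeta-F_k(x_j)}.
$$
By the Borel--Cantelli lemma, almost every $\zeta\in\C$ is at distance at least $1/k$ from $z_k$ and from all the $y_{j,k}$, for all large $k$. For such $\zeta$ the terms of \eqref{identity} with index $k$ are $O(k^3r_+^k)$, by \eqref{taylor}. Lemma~\ref{lem-unique} now shows that \eqref{identity}, proved so far for $|\zeta|>1$, holds for almost every $\zeta\in\C$.

\smallskip
{\em Step 2: a blow-up.} We claim that
\begin{equation}\label{paired}
\sum_js_j\delta_{x_j}=0.
\end{equation}
Let $k\to\infty$ along a subsequence, chosen by the diagonal argument so that for every $l\in\Z$ the letter $v_{k+l}$ is eventually equal to some $i_l$, and
$$
z_{k+l}\to z^*_l\in D'\cap\K,\qquad\frac{\gam_{k+l}}{\gam_k}\to a_l\ne0,\qquad\frac{z_{k+l}-z_k}{\gam_k}\to b_l\in\C\cup\{\infty\}.
$$
Then $z^*_{l+1}=f_{i_l}(z^*_l)$. Let $J=\{l\in\Z:\ i_l=i_0,\ b_l\ne\infty\}$. Clearly $0\in J$, and $z^*_l=z^*_0$ for $l\in J$.

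Take $i=i_0$ in \eqref{identity}, substitute $\zeta=z_k+\gam_kw$, and multiply by $\gam_k\gam_{k+1}$. As a function of $w$, the second sum then tends to zero in $L^1_{\rm loc}$, since $\sum|c_{j,k}|<\infty$. The terms of the first sum become
$$
T_{k,l}(w)=\gam_k\gam_{k+1}\Lambda_{k+l}(z_k+\gam_kw).
$$
Recall that $F_{k+l}(x_j)=z_{k+l}+\gam_{k+l}\,g_{k+l}(x_j)$. Hence for fixed $l$ with $i_l=i_0$, the functions $T_{k,l}$ converge in $L^1_{\rm loc}$ to zero if $l\notin J$, and to
$$
T_l(w)=\frac1{a_l}\sum_j\frac{s_j}{w-b_l-a_lg(x_j)}\qquad\mbox{if}\ l\in J.
$$
To sum over $l$, write $a=|\gam_{k+l}/\gam_k|$ and $b=(z_{k+l}-z_k)/\gam_k$, and let $w_j=(F_{k+l}(x_j)-z_k)/\gam_k$. For $w$ in a fixed disc and $k$ large, the definition of $\Lambda_{k+l}$ and \eqref{taylor} give
\begin{equation}\label{twobounds}
|T_{k,l}(w)|\le\frac Ca\sum_j\frac1{|w-w_j|};\qquad|T_{k,l}(w)|\le\frac{Ca}{|w-b|^3}\ \ \mbox{if}\ |w-b|>Ca.
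\end{equation}
For $l\le0$, the first bound shows that the integral of $|T_{k,l}|^{1/2}$ over the disc is $O(a^{-1/2})$. For $l>0$, use the first bound where $|w-b|\le Ca$ and the second elsewhere; the integral is then $O(a+a^{1/2})$. In both cases it is $O(r_+^{|l|/2})$, uniformly in $k$. We may therefore pass to the limit term by term in $L^{1/2}_{\rm loc}$, and we find that
\begin{equation}\label{limit}
\sum_{l\in J}T_l(w)=0\quad\mbox{for almost every}\ w\in\C.
\end{equation}

Suppose that \eqref{paired} fails. Since $g$ is injective, the integer-valued measure $\nu=\sum_js_j\delta_{g(x_j)}$ is non-zero. It has total mass zero, so it has at least two atoms. In particular $T_0\not\equiv0$, and \eqref{limit} forces $J\ne\{0\}$. Thus $z^*_0$ lies on a directed cycle of $\Gamma$. Let $\ell$ be its length, $\lambda$ its multiplier, and $\phi$ the composition of the maps $f_i$ along it, so that $\phi(z^*_0)=z^*_0$ and $\phi'(z^*_0)=\lambda$.

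By (G1), each $l\in J$ has the form $n\ell$, and between the times $0$ and $l$ the limit orbit winds $|n|$ times around this cycle. Hence $a_l=\lambda^n$, and $z_{k+l}=\phi^n(z_k)$ for large $k$, where for $n<0$ we use the local inverse of $\phi$ at $z_0^*$. It follows that
$$
z_{k+l}-z_k=\bigl(\lambda^n-1+o(1)\bigr)(z_k-z^*_0).
$$
Taking any $l\in J\setminus\{0\}$, we see that $w_*=\lim_k(z^*_0-z_k)/\gam_k$ exists and is finite. Then for all $l=n\ell\in J$,
$$
b_l=(1-\lambda^n)w_*,\qquad b_l+a_lg(x_j)=w_*+\lambda^n\bigl(g(x_j)-w_*\bigr).
$$
So the poles of the functions $T_l$ accumulate only at $w_*$ and $\infty$. The bounds \eqref{twobounds} pass to the limit, and show that the series in \eqref{limit} converges as a series of meromorphic functions, locally uniformly on $\C\setminus\{w_*\}$.

Let $w_0\ne w_*$ be an atom of $\nu$. The residue of the series at $w_0$ is
$$
\sum_{n:\ n\ell\in J}\lambda^{-n}\,\nu\bigl(\{w_*+\lambda^{-n}(w_0-w_*)\}\bigr).
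$$
This is a finite integer combination of powers of $\lambda$, in which the coefficient of $\lambda^0$ is $\nu(\{w_0\})\ne0$. It vanishes by \eqref{limit}, contradicting (G2). This proves \eqref{paired}.

\smallskip
{\em Step 3: conclusion.} By \eqref{paired}, all the functions $\Lambda_k$ vanish identically. So \eqref{identity} says that, for each letter $i$, the Cauchy transform of the finite complex measure
$$
\sum_{(j,k):\ \om^j_k=i}c_{j,k}\,\delta_{y_{j,k}}
$$
is zero almost everywhere. Applying $\bar\partial$ in the sense of distributions shows that the measure itself is zero. Its mass at a point $y$ is the total weight on the edge $(y,i)$, and the lemma follows.
\end{proof}

This finishes the proof of Theorem~\ref{th-moment}, and with it that of Theorem~\ref{th-main}.

\begin{thebibliography}{99}

\bibitem{ACWW} A. Algom, Y. Chang, M. Wu, and Y.-L. Wu. Van der Corput and metric theorems for geometric progressions for self-similar measures. {\em Math. Ann.}, 2025.

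\bibitem{ARW1} A. Algom, F. Rodriguez Hertz, and Z. Wang. Polynomial Fourier decay and a cocycle version of Dolgopyat's method for self conformal measures. Preprint, 2023.

\bibitem{ARW2} A. Algom, F. Rodriguez Hertz, and Z. Wang. Spectral gaps and Fourier decay for self-conformal measures in the plane. Preprint, 2024.

\bibitem{BB} S. Baker and A. Banaji. Polynomial Fourier decay for fractal measures and their pushforwards. {\em Math. Ann.}, 392, 2025.

\bibitem{BS} S. Baker and T. Sahlsten. Spectral gaps and Fourier dimension for self-conformal sets with overlaps. Preprint, 2023.

\bibitem{BKT} B. B\'ar\'any, I. Kolossv\'ary, and S. Troscheit. On exponential separation of analytic self-conformal sets on the real line. To appear.

\bibitem{BSSS} B. B\'ar\'any, K. Simon, B. Solomyak, and A. \'Spiewak. Typical absolute continuity for classes of dynamically defined measures. {\em Adv. Math.}, 399, 2022.

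\bibitem{Beu} A. Beurling. Sur les fonctions limites quasi analytiques des fractions rationnelles. In {\em Eighth Scandinavian Mathematical Congress}, Stockholm, 1934.

\bibitem{Blu} C. Bluhm. Random recursive construction of Salem sets. {\em Ark. Mat.}, 34, 1996.

\bibitem{BD} J. Bourgain and S. Dyatlov. Fourier dimension and spectral gaps for hyperbolic surfaces. {\em Geom. Funct. Anal.}, 27, 2017.

\bibitem{CS} S. Chandra and B. Solomyak. Absolute continuity of measures generated by parametrized holomorphic IFS. arXiv:2612.33104.

\bibitem{Cor} A. C\'ordoba. A note on Bochner--Riesz operators. {\em Duke Math. J.}, 46, 1979.

\bibitem{Eks} F. Ekstr\"om. Fourier dimension of random images. {\em Ark. Mat.}, 54, 2016.

\bibitem{Erd1} P. Erd\H{o}s. On a family of symmetric Bernoulli convolutions. {\em Amer. J. Math.}, 61, 1939.

\bibitem{Erd2} P. Erd\H{o}s. On the smoothness properties of a family of Bernoulli convolutions. {\em Amer. J. Math.}, 62, 1940.

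\bibitem{FY} D.-J. Feng and T.-H. Yi. On the Rajchman property of homogeneous self-affine measures. arXiv:2609.23474.

\bibitem{FR} Z. Feng and A. Rapaport. Dimension of self-conformal measures associated to an exponentially separated holomorphic IFS. arXiv:2608.17137.

\bibitem{Fin} H. Finner. A generalization of H\"older's inequality and some probability inequalities. {\em Ann. Probab.}, 20, 1992.

\bibitem{Hor} L. H\"ormander. {\em The Analysis of Linear Partial Differential Operators I}. Springer, 1983.

\bibitem{JS} T. Jordan and T. Sahlsten. Fourier transforms of Gibbs measures for the Gauss map. {\em Math. Ann.}, 364, 2016.

\bibitem{Kae} A. K\"aenm\"aki. Exponential separation of self-conformal systems. arXiv:2609.23743.

\bibitem{Kah1} J.-P. Kahane. Sur la distribution de certaines s\'eries al\'eatoires. {\em Bull. Soc. Math. France, M\'em.}, 25, 1971.

\bibitem{Kah2} J.-P. Kahane. {\em Some Random Series of Functions}. Second edition, Cambridge University Press, 1985.

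\bibitem{KH} V. Kaloshin and B. Hunt. Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I. {\em Ann. of Math.}, 165, 2007.

\bibitem{Kau1} R. Kaufman. Continued fractions and Fourier transforms. {\em Mathematika}, 27, 1980.

\bibitem{Kau2} R. Kaufman. On the theorem of Jarn\'{\i}k and Besicovitch. {\em Acta Arith.}, 39, 1981.

\bibitem{LW} I. {\L}aba and H. Wang. Decoupling and near-optimal restriction estimates for Cantor sets. {\em Int. Math. Res. Not.}, 2018.

\bibitem{Mat} P. Mattila. {\em Fourier Analysis and Hausdorff Dimension}. Cambridge University Press, 2015.

\bibitem{MY} C. G. Moreira and J.-C. Yoccoz. Stable intersections of regular Cantor sets with large Hausdorff dimensions. {\em Ann. of Math.}, 154, 2001.

\bibitem{PS} Y. Peres and W. Schlag. Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions. {\em Duke Math. J.}, 102, 2000.

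\bibitem{QR} M. Queff\'elec and O. Ramar\'e. Analyse de Fourier des fractions continues \`a quotients restreints. {\em Enseign. Math.}, 49, 2003.

\bibitem{Rap} A. Rapaport. Dimension of self-conformal measures associated to an exponentially separated analytic IFS on $\R$. Preprint, 2024.

\bibitem{SS} T. Sahlsten and C. Stevens. Fourier transform and expanding maps on Cantor sets. {\em Amer. J. Math.}, 146, 2024.

\bibitem{Sal} R. Salem. On singular monotonic functions whose spectrum has a given Hausdorff dimension. {\em Ark. Mat.}, 1, 1951.

\bibitem{Sol1} B. Solomyak. Fourier decay for self-similar measures. {\em Proc. Amer. Math. Soc.}, 149, 2021.

\bibitem{Sol2} B. Solomyak. Fourier decay for homogeneous self-affine measures. arXiv:2105.08129.

\bibitem{Sol3} B. Solomyak. Fourier decay and absolute continuity for typical homogeneous self-similar measures in $\R^d$ for $d\ge3$. arXiv:2508.14698.

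\bibitem{Sul} D. Sullivan. Differentiable structures on fractal-like sets, determined by intrinsic scaling functions on dual Cantor sets. {\em Proc. Sympos. Pure Math.}, 48, 1988.

\end{thebibliography}

\end{document}
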